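\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{problem*}{Problem}
\newtheorem*{theoremA*}{Theorem A}
\newtheorem*{theoremB*}{Theorem B}
\newtheorem*{theoremC*}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\pf}{\mathrm{pf}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}

\title{Uniqueness of smooth Fano models in arbitrary characteristic}
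\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that smooth K-polystable degenerations of a Fano variety are unique over every discrete valuation ring, including those of positive and mixed characteristic.
We also show that in the Matsusaka--Mumford theorem non-ruledness can be weakened to the absence of polar cylinders.
Both results give separated moduli spaces over $\mathbb{Z}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

In this article, $R$ is a discrete valuation ring with uniformizer $\pi$, fraction field $K$ and residue field $\Bbbk$. The characteristics of both fields are arbitrary.

By a \emph{smooth model} we mean a smooth projective $R$-scheme with geometrically connected fibers of dimension $n\geqslant 1$. Let $\cX$ and $\cY$ be smooth models, let $X$ and $Y$ be their geometric special fibers, and let
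$$
\phi\colon\cX_K\to\cY_K
$$
be an isomorphism. We say that $\phi$ \emph{extends} if it is induced by an isomorphism $\cX\cong\cY$. Matsusaka and Mumford proved in \cite{MM64} that $\phi$ extends provided that it respects polarizations and $X$ is not ruled. This is the classical source of separated moduli spaces, and it works in every characteristic. However, it says nothing about ruled varieties, and so it misses a large part of the Fano varieties.

In residue characteristic zero, the Fano case is well understood. Corti and Park studied del Pezzo surfaces \cite{Co96,Pa01}, and Cheltsov gave a criterion in terms of $\alpha$-invariants \cite{Ch09}. The uniqueness of K-polystable degenerations was proved by analytic methods for smoothable Fano varieties \cite{SSY16,LWX19}, and then by Blum and Xu for all Fano varieties with Kawamata log terminal singularities \cite{BX19}. The latter proof relies on inversion of adjunction and on the Minimal Model Program. In positive residue characteristic, there are results for special classes of varieties, such as complete intersections \cite{Be13}, but as far as we know the following has remained open even for smooth models.

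\begin{problem*}
Are K-polystable degenerations of Fano varieties unique in positive and mixed characteristic? More generally, for which ruled varieties does the conclusion of the Matsusaka--Mumford theorem hold?
\end{problem*}

We answer the first question for smooth models, and we give a geometric sufficient condition for the second one.

Let $X$ be a smooth Fano variety over an algebraically closed field. A \emph{divisorial valuation} on $X$ is a valuation $w=q\ord_E$, where $q$ is a positive rational number and $E$ is a prime divisor on a normal variety $X'$ with a birational morphism to $X$. Its log discrepancy is $A(w)=q(1+\ord_E K_{X'/X})$. For a section $s$ of a line bundle, $w(s)$ denotes the value of $w$ on a local equation of $s$ at the center of $w$. Put $N_m=h^0(X,-mK_X)$ and
$$
W_m(w)=\int_0^\infty\dim\left\{s\in H^0(X,-mK_X)\ \middle|\ w(s)\geqslant\lambda\right\}d\lambda .
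$$
Equivalently, $W_m(w)$ is the maximum of $\sum w(s_i)$ over all bases $s_1,\ldots,s_{N_m}$. The $\beta$-invariant of $w$ is
$$
\beta(w)=A(w)-\limsup_{m\to\infty}\frac{W_m(w)}{mN_m}.
$$
A nontrivial $\mathbb{G}_m$-action on $X$ decomposes each $H^0(X,-mK_X)$ into weight spaces. If $\wt(s)$ is the smallest weight that occurs in $s$, then $s/s'\mapsto\wt(s)-\wt(s')$ is a valuation. Its positive multiples are said to be \emph{induced} by the action.

\begin{definition}
\label{definition:K}
The variety $X$ is \emph{K-stable} (resp. \emph{K-semistable}) if $\beta(w)>0$ (resp. $\beta(w)\geqslant 0$) for every divisorial valuation $w$. It is \emph{K-polystable} if it is K-semistable and every divisorial valuation $w$ with $\beta(w)=0$ is induced by a $\mathbb{G}_m$-action.
\end{definition}

In characteristic zero, these conditions are equivalent to the ones given by test configurations (see \cite{Fu19,Li17,BX19}). We use them as the definition in every characteristic. Similarly, Tian's invariant $\alpha(X)$ is the infimum of the numbers $mA(w)/w(s)$ over all divisorial valuations $w$ and all nonzero sections $s$ of $-mK_X$ with $m\geqslant 1$.

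\begin{theoremA*}
Let $\cX$ and $\cY$ be smooth models such that $X$ and $Y$ are Fano varieties, and let $\phi\colon\cX_K\to\cY_K$ be an isomorphism.
\begin{enumerate}
\item If $X$ is K-stable and $Y$ is K-semistable, then $\phi$ extends.
\item If $X$ and $Y$ are K-polystable, then $X\cong Y$.
\item If $\alpha(X)+\alpha(Y)>1$, then $\phi$ extends.
\end{enumerate}
\end{theoremA*}

\begin{example}
The projective line is K-polystable, and the automorphism $x\mapsto\pi x$ of $\mathbb{P}^1_K$ does not extend to $\mathbb{P}^1_R$. Thus, in (2) one cannot conclude that $\phi$ extends.
\end{example}

The main step is Theorem~\ref{theorem:valuation}, which replaces inversion of adjunction. It turns the divisor $Y$ over $\cX$ into a divisorial valuation on $X$ without increasing the log discrepancy. To prove it, we expand the $R$-points of $\cX$ in Teichm\"uller digits and observe that, for a suitable grading, carries are terms of lower degree. Hence, sets of $R$-points degenerate to sets of arcs on $X$. No resolution of singularities, vanishing theorem of Kodaira type or finite generation is needed.

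Our second result is not restricted to Fano varieties. Let $L$ be an ample line bundle on a projective variety $X$. Following \cite{KPZ11}, an \emph{$L$-polar cylinder} is a non-empty open subset $U\cong Z\times\mathbb{A}^1$ of $X$ whose complement is the support of a divisor in $|mL|$ for some $m\geqslant 1$.

\begin{theoremB*}
Let $\cX$ and $\cY$ be smooth models with ample line bundles $\cL$ and $\cM$, and let $\phi\colon\cX_K\to\cY_K$ be an isomorphism such that $\phi^*\cM_K\cong\cL_K$. If $X$ contains no $\cL|_X$-polar cylinder, then $\phi$ extends.
\end{theoremB*}

A variety that contains a cylinder is ruled, so Theorem~B contains the Matsusaka--Mumford theorem for smooth models. It also applies to many ruled varieties, and even to rational ones (see Example~\ref{example:del-Pezzo}).

Fix a polynomial $P$ of degree $n$ and put $N=P(1)-1$. Let $H_P$ be the open subscheme of the Hilbert scheme of $\mathbb{P}^N_{\mathbb{Z}}$ that parametrizes smooth geometrically connected subvarieties $X$ with Hilbert polynomial $P$ such that $H^0(\mathbb{P}^N,\mathcal{O}(1))\to H^0(X,\mathcal{O}(1))$ is bijective and $\mathcal{O}_X(1)$ has no higher cohomology. Then $\mathfrak{M}_P=[H_P/\mathrm{PGL}_{N+1}]$ is the moduli stack of such polarized varieties. In general, it is not separated.

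\begin{theoremC*}
The stack $\mathfrak{M}_P$ has a separated open substack that contains every pair $(X,L)$ such that either $X$ is a K-stable Fano variety, or $X$ contains no $L$-polar cylinder. This substack has a coarse moduli space, which is a separated algebraic space of finite type over $\mathbb{Z}$.
\end{theoremC*}

All these results concern smooth special fibers. Unlike \cite{BX19}, we do not treat singular ones (see Remark~\ref{remark:limits}).

\section{Sections, arcs and log discrepancies}
\label{section:arcs}

The ring $R$ is dominated by a complete discrete valuation ring with residue field $\overline{\Bbbk}$. The closure of the graph of $\phi$ commutes with this faithfully flat base change, so the base change does not affect whether $\phi$ extends. Hence, in Sections~\ref{section:arcs}--\ref{section:cylinders} we assume that $R$ is complete and $\Bbbk$ is algebraically closed. We identify the function fields of $\cX$ and $\cY$ by $\phi$. The special fibers give two valuations $\ord_X$ and $\ord_Y$ of this field.

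\begin{lemma}
\label{lemma:charts}
Let $\cL$ and $\cM$ be ample line bundles on $\cX$ and $\cY$ such that $\phi^*\cM_K\cong\cL_K$. Suppose that $\phi$ does not extend. Then there are affine open subsets $\cU=\Spec B\subset\cX$ and $\cV=\Spec B'\subset\cY$, which meet the special fibers, such that
\begin{enumerate}
\item one has $B\subset B'$ and $B[1/\pi]=B'[1/\pi]$;
\item the homomorphism $B/\pi B\to B'/\pi B'$ is not injective;
\item there is an \'etale morphism $(x_1,\ldots,x_n)\colon\cU\to\mathbb{A}^n_R$;
\item the set $\cV$ is the non-vanishing locus of a section of a power of $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\ord_X=\ord_Y$. After multiplication by a power of $\pi$, the isomorphism $\phi^*\cM_K\cong\cL_K$ matches local generators at the common generic point of $X$ and $Y$. By normality, it identifies $H^0(\cX,\cL^m)$ with $H^0(\cY,\cM^m)$ for every $m$. Taking $\mathrm{Proj}$, we see that $\phi$ extends, which is a contradiction.

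Thus, the center $z\in X$ of $\ord_Y$ on $\cX$ is not the generic point of $X$. Since $\cL$ is ample, some power $\cL^m$ has a section $h$ whose non-vanishing locus $\cU$ is a neighborhood of $z$ small enough to satisfy (3). For a suitable integer $e$, the product $\pi^eh$ is a section of $\cM^m$ that does not vanish identically on $Y$. Let $\cV$ be its non-vanishing locus. Then $\cU$ and $\cV$ are affine and have the same generic fiber. The ring $B'$ consists of the elements $f\in B[1/\pi]$ with $\ord_Y(f)\geqslant 0$. It contains $B$, because $z\in\cU$. The kernel in (2) is the prime ideal of $z$, which is not zero.
\end{proof}

Until the end of this section, we keep the notation of Lemma~\ref{lemma:charts}. Put $B_0=B/\pi B$ and $U=\Spec B_0$, and denote by $\bar f\in B_0$ the image of $f\in B$. Regard $dx_1\wedge\cdots\wedge dx_n$ as a rational section of $\omega_{\cY/R}$, and put
\begin{equation}
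\label{equation:a}
a=\ord_Y\left(dx_1\wedge\cdots\wedge dx_n\right).
\end{equation}
This is the log discrepancy of $Y$ with respect to the pair $(\cX,X)$. Our goal is

\begin{theorem}
\label{theorem:valuation}
There is a $\mathbb{Z}$-valued divisorial valuation $w$ with center in $U$ such that
$$
A(w)\leqslant a\qquad\text{and}\qquad w(\bar f)\geqslant\ord_Y(f)\ \text{ for every } f\in B.
$$
\end{theorem}

The use of jets for inversion of adjunction is due to Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY03}. For a smooth variety $X$, let $J_m(X)$ be its scheme of $m$-jets, and let $J_\infty(X)$ be its arc space. We say that $C\subset J_\infty(X)$ is \emph{thick} if it is the preimage of an irreducible closed subset of some $J_m(X)$ that does not dominate $X$. The codimension of this subset is denoted by $\codim C$. The order of vanishing along the generic arc of $C$ is a valuation $\ord_C$. We need the following result, proved in \cite{ELM04} in characteristic zero and by Zhu in general.

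\begin{theorem}[{\cite[Theorem~A]{Zh17}}]
\label{theorem:Zhu}
Let $X$ be a smooth variety over an algebraically closed field. For every thick set $C$, the valuation $\ord_C$ is divisorial. For every $\mathbb{Z}$-valued divisorial valuation $w$, there is a largest thick set $C(w)$ with $\ord_{C(w)}=w$, and $\codim C(w)=A(w)$. In particular, $A(\ord_C)\leqslant\codim C$ for every thick set $C$.
\end{theorem}

Let $D^\alpha\colon B\to B$, where $\alpha\in\mathbb{Z}_{\geqslant 0}^n$, be the Hasse derivatives with respect to the coordinates $x_i$. These coordinates identify $J_m(U)$ with the spectrum of the graded ring
$$
P_m=B_0\left[x_{il}\ \middle|\ 1\leqslant i\leqslant n,\ 1\leqslant l\leqslant m\right],\qquad \deg B_0=0,\quad\deg x_{il}=l.
$$
Put $P_\infty=\bigcup P_m$. The value of $\bar f$ on the universal arc is
$$
\sum_{\alpha}\overline{D^\alpha f}\ \prod_{i=1}^n\Big(\sum_{l\geqslant 1}x_{il}t^l\Big)^{\alpha_i}=\sum_{j\geqslant 0}\bar f_jt^j,
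$$
where $\bar f_j\in P_j$ is homogeneous of degree $j$.

Next we describe the $R$-points of $\cU$ in the manner of Greenberg \cite{Gr61}. Suppose first that $R$ has mixed characteristic $(0,p)$, so that it is a finite totally ramified extension of the ring of Witt vectors $\mathsf{W}(\Bbbk)$. For a reduced $\Bbbk$-algebra $S$, let $S^{\pf}$ be its perfect closure, put $R_S=\mathsf{W}(S^{\pf})\otimes_{\mathsf{W}(\Bbbk)}R$, and let $[s]\in R_S$ be the Teichm\"uller lift of $s\in S^{\pf}$. If $R$ has equal characteristic, we write $R=\Bbbk[[\pi]]$ and put $S^{\pf}=S$, $R_S=S[[\pi]]$ and $[s]=s$. In both cases, the map $s\mapsto[s]$ is multiplicative, and every element of $R_S$ has a unique expansion $\sum_{j\geqslant 0}[s_j]\pi^j$ with \emph{digits} $s_j\in S^{\pf}$ (see \cite[Chapter~II]{Se79}).

Since $\cU\to\mathbb{A}^n_R$ is \'etale, a point $\gamma\in\cU(R)$ amounts to its reduction $u\in U(\Bbbk)$ together with arbitrary digits $x_{il}\in\Bbbk$ such that
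$$
x_i(\gamma)=[\bar x_i(u)]+\sum_{l\geqslant 1}[x_{il}]\pi^l.
$$
This gives a bijection
\begin{equation}
\label{equation:bijection}
\cU\left(R/\pi^{m+1}\right)=J_m(U)(\Bbbk),
\end{equation}
which allows us to evaluate elements of $P_m^{\pf}$ at $\gamma$. The grading of $P_m$ extends to $P_m^{\pf}$, with non-negative rational degrees. By the degree of an element we mean the largest degree of its homogeneous components.

\begin{lemma}
\label{lemma:digits}
For every $f\in B$, there are elements $f^{(j)}\in P_j^{\pf}$ such that
$$
f(\gamma)=\sum_{j\geqslant 0}\left[f^{(j)}(\gamma)\right]\pi^j
$$
for all $\gamma\in\cU(R)$, and $f^{(j)}-\bar f_j$ has degree less than $j$.
\end{lemma}

\begin{proof}
By \'etaleness, there is a unique $R$-homomorphism $\sigma\colon B\to R_{B_0}$ that lifts $B\to B_0^{\pf}$ and satisfies $\sigma(x_i)=[\bar x_i]$. By Taylor's formula, $f(\gamma)$ is the value at $\gamma$ of the element
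$$
\sum_\alpha\sigma\left(D^\alpha f\right)\prod_{i=1}^n\Big(\sum_{l\geqslant 1}[x_{il}]\pi^l\Big)^{\alpha_i}\in R_{P_\infty}.
$$
We let $f^{(j)}$ be the digits of this element.

Expand each $\sigma(D^\alpha f)$ in digits and multiply out, without collecting any terms. We obtain a sum of terms $[c]\pi^j$, finitely many for each $j$, where $c\in P_j^{\pf}$ is homogeneous of degree at most $j$. The terms with $\deg c=j$ come from the initial digits $\overline{D^\alpha f}$, so the corresponding elements $c$ add up to $\bar f_j$. In equal characteristic, this completes the proof.

In mixed characteristic, we must take carries into account. One has
$$
[c_1]+\cdots+[c_r]=[c_1+\cdots+c_r]+\sum_{i\geqslant 1}\left[\Phi_i(c_1,\ldots,c_r)^{1/p^i}\right]p^i,
$$
where $\Phi_i$ is a universal homogeneous polynomial of degree $p^i$ over $\mathbb{F}_p$. Moreover, $p^i=\sum_{l\geqslant i}[e_{il}]\pi^l$ with $e_{il}\in\Bbbk$. Thus, if $c_1,\ldots,c_r\in P_j^{\pf}$ have degree at most $j$, then $\sum[c_\nu]\pi^j$ equals $[\sum c_\nu]\pi^j$ plus terms $[c]\pi^l$, finitely many for each $l$, with $c\in P_j^{\pf}$ and $\deg c\leqslant j<l$. We apply this for $j=0,1,2,\ldots$ in turn. Every term carried to the position $l$ has degree less than $l$, and the assertion follows.
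\end{proof}

The next lemma is the easy half of the change of variables in motivic integration (cf. \cite{DL99,Se04}).

\begin{lemma}
\label{lemma:dimension}
For every $m\gg 0$, there is an irreducible closed subset $Z\subset J_m(U)$ of codimension at most $a$ on which $f^{(j)}$ vanishes whenever $f\in B$, $j\leqslant m$ and $j<\ord_Y(f)$.
\end{lemma}

\begin{proof}
Choose an affine open subset $\cV'\subset\cV$ with non-empty special fiber $V'$ and \'etale coordinates $y_1,\ldots,y_n$ such that the determinant of the matrix $T=(\partial x_i/\partial y_j)$ is $\pi^a$ times a unit. Using \eqref{equation:bijection} for both $\cV'$ and $\cU$, we obtain from the morphism $\cV'\to\cU$ a map
$$
\psi\colon J_m(V')(\Bbbk)\to J_m(U)(\Bbbk).
$$
By Lemma~\ref{lemma:digits} applied to the functions $x_i$ on $\cV'$, the map $\psi$ is a morphism of varieties, after composition with a power of Frobenius in the case of mixed characteristic. So the theorem on the dimension of fibers applies to $\psi$. Let $Z$ be the closure of its image. If $\ord_Y(f)>j$, then $f\in\pi^{j+1}B'$, and hence $f^{(j)}$ vanishes on $Z$. Since $J_m(V')$ and $J_m(U)$ are irreducible of the same dimension, it remains to show that the fibers of $\psi$ have dimension at most $a$.

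Choose $e\geqslant 1$ such that $\pi^{-e}B$ contains a set of generators of the $R$-algebra $B'$, and let $m\geqslant\max(2e,a)$. Suppose that $\gamma,\gamma'\in\cV'(R)$ have the same image in $\cU(R/\pi^{m+1})$. Then $\gamma\equiv\gamma'$ modulo $\pi^{m+1-e}$. Put $\eta=y(\gamma')-y(\gamma)\in R^n$. Since $2(m+1-e)\geqslant m+1$, Taylor's formula gives
$$
T(\gamma)\,\eta\equiv 0\pmod{\pi^{m+1}}.
$$
Write $T(\gamma)=T_1\,\mathrm{diag}(\pi^{a_1},\ldots,\pi^{a_n})\,T_2$ with $T_1,T_2\in\mathrm{GL}_n(R)$, so that $\sum a_i=a$. Then
$$
\eta\equiv T_2^{-1}\Big(\sum_{l=m+1-a_i}^{m}[c_{il}]\pi^l\Big)_{1\leqslant i\leqslant n}\pmod{\pi^{m+1}}
$$
for some $c_{il}\in\Bbbk$. For fixed $\gamma$, the digits of $y(\gamma)+\eta$ in positions up to $m$ are polynomials in these $a$ parameters, or in their $p$-power roots in mixed characteristic. Hence, the fiber of $\psi$ through $\gamma$ has dimension at most $a$.
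\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:valuation}]
Let $C_m\subset J_m(U)$ be the common zero locus of the functions $\bar f_j$ with $f\in B$, $j\leqslant m$ and $j<\ord_Y(f)$. We claim that $\codim C_m\leqslant a$ for $m\gg 0$.

Take $Z$ as in Lemma~\ref{lemma:dimension}. For $\lambda\in\Bbbk$ and $z\in J_m(U)$, let $\lambda\cdot z$ be obtained from $z$ by multiplying each coordinate $x_{il}$ by $\lambda^l$. Let $\mathcal{Z}\subset J_m(U)\times\mathbb{A}^1$ be the closure of the set
$$
\left\{(\lambda\cdot z,\lambda)\ \middle|\ z\in Z,\ \lambda\ne 0\right\}.
$$
It is irreducible of dimension $\dim Z+1$. Its fiber $Z_0$ over $\lambda=0$ contains the points $0\cdot z$, so it is not empty, and hence $\dim Z_0=\dim Z$. Let $\bar f_j$ be one of the equations of $C_m$, and let $q$ be $1$ or a power of $p$ such that $(f^{(j)})^q\in P_m$. By Lemma~\ref{lemma:digits}, we have
$$
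\left(f^{(j)}\right)^q=\bar f_j^{\,q}+\sum_{d<qj}g_d,
$$
where $g_d$ is homogeneous of degree $d$. This function vanishes on $Z$. Therefore, the function $\bar f_j^{\,q}+\sum\lambda^{qj-d}g_d$ vanishes on $\mathcal{Z}$, and $\bar f_j$ vanishes on $Z_0$. Thus $Z_0\subset C_m$, which proves the claim.

The projection $J_{m+1}(U)\to J_m(U)$ is an $\mathbb{A}^n$-bundle that maps $C_{m+1}$ into $C_m$. So the codimension of $C_m$ is non-decreasing, and it is equal to a constant $c\leqslant a$ for $m\gg 0$. For such $m$, every component of $C_{m+1}$ of codimension $c$ is the preimage of a component of $C_m$ of codimension $c$. Hence, the preimages of these components in $J_\infty(U)$ form a decreasing sequence of non-empty finite collections. Let $C$ belong to all of them.

By construction, $\bar f_j$ vanishes on $C$ whenever $j<\ord_Y(f)$. By Lemma~\ref{lemma:charts}(2), there is $f\in B$ with $\bar f\ne 0$ and $\ord_Y(f)>0$, so $C$ does not dominate $U$. Thus $C$ is thick, and by Theorem~\ref{theorem:Zhu} the valuation $w=\ord_C$ has the required properties.
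\end{proof}

\section{Models with K-semistable fibers}
\label{section:K}

In this section, we prove Theorem~A. The comparison of two lattices of anticanonical sections is taken from \cite{BX19}. There, the polystable case goes through the finite generation of an associated graded algebra. We use Lemmas~\ref{lemma:product} and~\ref{lemma:subalgebra} instead.

Suppose that $X$ and $Y$ are Fano varieties and $\phi$ does not extend. We apply Section~\ref{section:arcs} to the anticanonical bundles, and then apply it again with $\cX$ and $\cY$ interchanged. We obtain integers $a$ and $b$ as in \eqref{equation:a}, and $\mathbb{Z}$-valued divisorial valuations $w$ on $X$ and $w'$ on $Y$ with
\begin{equation}
\label{equation:ab}
0<A(w)\leqslant a,\qquad 0<A(w')\leqslant b.
\end{equation}
Fix $r$ such that all positive multiples of $-rK_X$ and $-rK_Y$ are very ample and have no higher cohomology. For $m$ divisible by $r$, consider the lattices
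$$
\Lambda_m=H^0\big(\cX,\omega_{\cX/R}^{-m}\big),\qquad\Lambda'_m=H^0\big(\cY,\omega_{\cY/R}^{-m}\big)
$$
in the same $K$-vector space of dimension $N_m$. Their reductions modulo $\pi$ are the graded pieces of the rings
$$
\Gamma_X=\bigoplus_{r\mid m}H^0(X,-mK_X),\qquad\Gamma_Y=\bigoplus_{r\mid m}H^0(Y,-mK_Y).
$$

\begin{lemma}
\label{lemma:sections}
If $s\in\Lambda_m\cap\pi^d\Lambda'_m$ for some $d\in\mathbb{Z}$, then
$$
w\left(s|_X\right)\geqslant ma+d,\qquad w'\big((\pi^{-d}s)|_Y\big)\geqslant mb-d.
$$
\end{lemma}

\begin{proof}
Write $s=f\,(dx_1\wedge\cdots\wedge dx_n)^{-m}$ with $f\in B$. By \eqref{equation:a}, the order of $s$ along $Y$ as a section of $\omega_{\cY/R}^{-m}$ is
\begin{equation}
\label{equation:order}
\ord_Y(s)=\ord_Y(f)-ma.
\end{equation}
This is at least $d$, so the first inequality follows from Theorem~\ref{theorem:valuation}. The second one is symmetric, because $\pi^{-d}s\in\Lambda'_m\cap\pi^{-d}\Lambda_m$.
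\end{proof}

Consider the bigraded $\Bbbk$-algebra $G=\bigoplus G_{m,d}$, where
$$
G_{m,d}=\frac{\Lambda_m\cap\pi^d\Lambda'_m}{(\pi\Lambda_m\cap\pi^d\Lambda'_m)+(\Lambda_m\cap\pi^{d+1}\Lambda'_m)}.
$$
Let $\mathrm{gr}_w\Gamma_X$ and $\mathrm{gr}_{w'}\Gamma_Y$ be the associated graded rings for the filtrations given by $w$ and $w'$. They are domains. By Lemma~\ref{lemma:sections}, we have ring homomorphisms
$$
\theta\colon G\to\mathrm{gr}_w\Gamma_X,\qquad\theta'\colon G\to\mathrm{gr}_{w'}\Gamma_Y,
$$
which send the class of $s$ in $G_{m,d}$ to the class of $s|_X$ at level $ma+d$ and to the class of $(\pi^{-d}s)|_Y$ at level $mb-d$, respectively. Their kernels $I$ and $I'$ are bigraded prime ideals. We write $G_m$, $I_m$ and $I'_m$ for the parts of degree $m$.

\begin{lemma}
\label{lemma:kernels}
One has $\dim G_m=N_m$ and
$$
\dim I_m+\dim I'_m\leqslant W_m(w)+W_m(w')-m(a+b)N_m.
$$
\end{lemma}

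\begin{proof}
By the theory of elementary divisors, there are a basis $s_1,\ldots,s_{N_m}$ of $\Lambda_m$ and integers $d_i$ such that the elements $\pi^{-d_i}s_i$ form a basis of $\Lambda'_m$. The classes of those $s_i$ for which $d_i=d$ form a basis of $G_{m,d}$. This gives the first assertion.

For each $d$, we may replace these $s_i$ by any other basis of their $R$-span. So we may assume that some of the $s_i$ give a basis of $I_m$. These satisfy $w(s_i|_X)\geqslant ma+d_i+1$, and the remaining ones satisfy $w(s_i|_X)\geqslant ma+d_i$. Since the sections $s_i|_X$ form a basis of $H^0(X,-mK_X)$, we get
$$
W_m(w)\geqslant maN_m+\sum d_i+\dim I_m.
$$
Choosing the basis according to $I'_m$ instead, we get
$$
W_m(w')\geqslant mbN_m-\sum d_i+\dim I'_m.
$$
It remains to add these inequalities.
\end{proof}

Dividing by $mN_m$ and using \eqref{equation:ab}, we obtain

\begin{corollary}
\label{corollary:beta}
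One has $\beta(w)+\beta(w')\leqslant 0$.
\end{corollary}

For the polystable case, we need two general lemmas.

\begin{lemma}
\label{lemma:product}
Let $v$ be a valuation induced by a $\mathbb{G}_m$-action on $X$. Then $\mathrm{gr}_v\Gamma_X\cong\Gamma_X$ as algebras graded by $m$. If moreover $\beta(v)=0$, then
$$
W_m(v)=mA(v)N_m+O(m^{n-1}).
$$
\end{lemma}

\begin{proof}
After rescaling, we may assume that $v(s/s')=\wt(s)-\wt(s')$. Let $s_0$ be an eigenvector of the smallest weight in $H^0(X,-rK_X)$. The coordinate ring of the smooth affine variety $\{s_0\ne 0\}$ is non-negatively graded, and $v$ assigns to a function the smallest degree of its components. By \cite{BB73}, after localization at an element of degree zero this ring becomes $F[z_1,\ldots,z_l]$, where $F$ is smooth of degree zero and $z_i$ has degree $e_i>0$. Thus $v$ is a monomial valuation, and $A(v)=\sum e_i$. Localizing further, we see that $\omega_X$ has a local generator of weight $\sum e_i$. Hence
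$$
v(s)=\wt(s)+mA(v)
$$
for every nonzero $s\in H^0(X,-mK_X)$. So the weight decomposition splits the filtration given by $v$, which proves the first assertion.

For $m\in\mathbb{Z}$, let $\mu(m)$ be the alternating sum of the weights of the lines $\det H^i(X,-mK_X)$. Then $W_m(v)=mA(v)N_m+\mu(m)$ for $m\gg 0$. The function $\mu$ is a polynomial of degree at most $n+1$. Indeed, if $\widetilde X\to\mathbb{P}^1$ is the $X$-bundle associated with the torsor $\mathbb{A}^2\setminus\{0\}\to\mathbb{P}^1$, then
$$
\chi\big(\widetilde X,-mK_{\widetilde X/\mathbb{P}^1}\big)=\chi\left(X,-mK_X\right)\pm\mu(m),
$$
with a sign that does not depend on $m$. By Serre duality, we have $\mu(-1-m)=(-1)^{n+1}\mu(m)$. Therefore
$$
\mu(m)=c\left(m+\tfrac12\right)^{n+1}+O(m^{n-1})
$$
for some constant $c$. The equality $\beta(v)=0$ means that $c=0$.
\end{proof}

\begin{lemma}
\label{lemma:subalgebra}
Let $X$ and $Y$ be smooth projective varieties of dimension $n$ with very ample line bundles $L$ and $M$. Suppose that a graded $\Bbbk$-algebra $Q$ has graded embeddings into both $\bigoplus H^0(X,L^m)$ and $\bigoplus H^0(Y,M^m)$, and that $Q_m$ has codimension $o(m^n)$ in both cases. Then $X\cong Y$.
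\end{lemma}

\begin{proof}
Take a nonzero $s\in H^0(Y,M^e)$. Counting dimensions, we get $sQ_m\cap Q_{m+e}\ne 0$ for $m\gg 0$. So $s$ is a ratio of homogeneous elements of $Q$, and we can regard it as a rational section of $L^e$ on $X$. Suppose that it has a pole along a prime divisor $D$, and choose a closed point $x\in D$. The subspace
$$
\left\{q\in Q_m\ \middle|\ s^mq\in Q_{m+em}\right\}
$$
has codimension $o(m^n)$ in $Q_m$, and hence in $H^0(X,L^m)$. Its elements vanish to order at least $m$ along $D$, and therefore at $x$. But $L$ is very ample, so vanishing to order $m$ at $x$ imposes $\binom{m+n-1}{n}\geqslant m^n/n!$ independent conditions on $H^0(X,L^m)$. This is a contradiction.

Thus $s\in H^0(X,L^e)$. By symmetry, the two section rings coincide inside the fraction field of $Q$, so that $X\cong Y$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
We may assume that $\phi$ does not extend, so the above construction applies. Corollary~\ref{corollary:beta} contradicts the hypothesis of (1).

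Suppose that $X$ and $Y$ are K-polystable. Then $\beta(w)=\beta(w')=0$ by Corollary~\ref{corollary:beta}, so both valuations are induced by $\mathbb{G}_m$-actions. By \eqref{equation:ab} and Lemmas~\ref{lemma:kernels} and~\ref{lemma:product}, we have
$$
\dim I_m+\dim I'_m=O(m^{n-1}).
$$
This forces $I=I'$. Indeed, if $g\in I_e\setminus I'_e$, then multiplication by $g$ embeds $G_m/I'_m$ into $I_{m+e}/(I_{m+e}\cap I'_{m+e})$, because $I'$ is prime. This gives $N_m=O(m^{n-1})$, which is false. So $I\subset I'$, and the opposite inclusion is symmetric. Now $Q=G/I$ embeds into both $\mathrm{gr}_w\Gamma_X\cong\Gamma_X$ and $\mathrm{gr}_{w'}\Gamma_Y\cong\Gamma_Y$, with codimension $O(m^{n-1})$ in degree $m$. Then $X\cong Y$ by Lemma~\ref{lemma:subalgebra}, which proves (2).

Finally, choose $s\in\Lambda_r$ that does not vanish at the center of $\ord_Y$ on $\cX$. By \eqref{equation:order}, we have $\ord_Y(s)=-ra$. So $(\pi^{ra}s)|_Y$ is a nonzero section of $-rK_Y$, and the value of $w'$ on it is at least $r(a+b)$ by Lemma~\ref{lemma:sections}. Thus $\alpha(Y)\leqslant b/(a+b)$. Similarly, $\alpha(X)\leqslant a/(a+b)$. This contradicts the hypothesis of (3).
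\end{proof}

\section{Models without polar cylinders}
\label{section:cylinders}

Recall that an \emph{iterative higher derivation} of an algebra is a sequence of linear operators $D_0=\mathrm{id},D_1,D_2,\ldots$ such that $f\mapsto\sum D_j(f)t^j$ is a ring homomorphism and $D_iD_j=\binom{i+j}{i}D_{i+j}$. It is \emph{locally finite} if all these series are polynomials. Locally finite iterative higher derivations are the same as $\mathbb{G}_a$-actions. If $\mathbb{G}_a$ acts nontrivially on an affine variety, then some non-empty principal open subset is isomorphic to $Z\times\mathbb{A}^1$, in any characteristic (see \cite[Chapter~I, \S1]{Mi78}). Hence, a projective variety $X$ contains an $L$-polar cylinder if and only if $\mathbb{G}_a$ acts nontrivially on the non-vanishing locus of some section of a power of $L$.

The following rescaling is an analog of the homogenization of $\mathbb{G}_a$-actions in \cite{DHM01}.

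\begin{lemma}
\label{lemma:rescaling}
Let $\Spec B'$ be an affine open subset of a smooth model $\cY$ that meets $Y$, and let $f_1,\ldots,f_l$ generate the $R$-algebra $B'$. Let $(D_j)$ be a $K$-linear iterative higher derivation of $B'[1/\pi]$. Suppose that one of the following holds:
\begin{enumerate}
\item the numbers $\ord_Y(D_jf_i)$ are bounded below, and one of them is negative;
\item the higher derivation is locally finite and nontrivial.
\end{enumerate}
Then $\mathbb{G}_a$ acts nontrivially on $\Spec B'/\pi B'$.
\end{lemma}

\begin{proof}
In both cases, the rational number
$$
c=\max\left\{-\frac{\ord_Y(D_jf_i)}{j}\ \middle|\ 1\leqslant i\leqslant l,\ j\geqslant 1\right\}
$$
exists, and in the first case it is positive. The numbers $\ord_Y(D_jf_i)+cj$ with $j\geqslant 1$ are non-negative, they are positive for $j\gg 0$, and one of them is zero. Write $c=c_1/c_2$ with $c_2>0$, and put $R_1=R[\varpi]$, where $\varpi^{c_2}=\pi$. The operators $\varpi^{c_1j}D_j$ form an iterative higher derivation that maps each $f_i$ into $B_1=B'\otimes_RR_1$, so it preserves $B_1$. The induced higher derivation of $B_1/\varpi B_1=B'/\pi B'$ is locally finite and nontrivial, because this is so on the generators.
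\end{proof}

\begin{theorem}[Theorem~B]
\label{theorem:cylinder}
Let $\cL$ and $\cM$ be ample line bundles on smooth models $\cX$ and $\cY$, and let $\phi\colon\cX_K\to\cY_K$ be an isomorphism such that $\phi^*\cM_K\cong\cL_K$. If $\phi$ does not extend, then $X$ contains an $\cL|_X$-polar cylinder, and $Y$ contains an $\cM|_Y$-polar cylinder.
\end{theorem}

\begin{proof}
By symmetry, it is enough to deal with $Y$. We use the notation of Lemma~\ref{lemma:charts}. For each coordinate $x_i$, the Hasse derivatives with respect to $x_i$ form an iterative higher derivation of $B[1/\pi]=B'[1/\pi]$. If $\pi^ef\in B$, then all derivatives of $f$ lie in $\pi^{-e}B\subset\pi^{-e}B'$. So their orders along $Y$ are bounded below.

Suppose that none of these $n$ higher derivations satisfies Lemma~\ref{lemma:rescaling}(1). Then they all preserve $B'$, and hence so do all the operators $D^\alpha$. Thus, the kernel $\mathfrak{p}$ of $B/\pi B\to B'/\pi B'$ is stable under all $D^\alpha$. Then every element of $\mathfrak{p}$ has zero Taylor series at any closed point of the zero locus of $\mathfrak{p}$. This gives $\mathfrak{p}=0$, contrary to Lemma~\ref{lemma:charts}(2).

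Therefore, $\mathbb{G}_a$ acts nontrivially on $\Spec B'/\pi B'$, and we conclude by Lemma~\ref{lemma:charts}(4).
\end{proof}

\begin{example}
\label{example:del-Pezzo}
Suppose that $\Bbbk$ has characteristic zero. A smooth del Pezzo surface $S$ of degree at most $3$ contains no $(-K_S)$-polar cylinder (see \cite{CPW16}), so Theorem~B applies to these rational surfaces. More generally, let $X$ be a smooth projective variety with a fibration over a non-uniruled base whose general fiber is such a surface $S$. Let $L$ be an ample line bundle such that $L|_S$ is a multiple of $-K_S$. The affine lines of an $L$-polar cylinder would lie in the fibers, and would give a $(-K_S)$-polar cylinder in $S$. Thus, Theorem~B applies to $(X,L)$, whether or not $X$ is ruled.
\end{example}

\begin{example}
\label{example:singular}
In Theorem~B, it is not enough to assume that $\cX$ alone is smooth. Let $R=\mathbb{C}[[\pi]]$, and let $\cX$ and $\cY$ be given in $\mathbb{P}^3_R$ by
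$$
xt^2+y^3+z^3+x^3=0\qquad\text{and}\qquad xt^2+y^3+z^3+\pi^6x^3=0.
$$
The map $[x:y:z:t]\mapsto[\pi^3x:\pi y:\pi z:t]$ identifies $\cY_K$ with $\cX_K$. Here $X$ is a smooth cubic surface, while $Y$ has a singular point of type $\mathrm{D}_4$.
\end{example}

\section{Moduli over the integers}
\label{section:moduli}

Now $R$ is again an arbitrary discrete valuation ring. To prove Theorem~C, we first show that both of our conditions pass from the special fiber to the generic one.

\begin{lemma}
\label{lemma:generization}
Let $\cX$ be a smooth model with an ample line bundle $\cL$.
\begin{enumerate}
\item If $X$ contains no $\cL|_X$-polar cylinder, then $\cX_{\overline K}$ contains no $\cL_{\overline K}$-polar cylinder.
\item If $X$ is a K-stable Fano variety, then so is $\cX_{\overline K}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $K$ by a finite extension, and $R$ by a discrete valuation ring of this extension that dominates $R$.

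Suppose that $\cX_{\overline K}$ contains a polar cylinder $\{h\ne 0\}$. We may assume that it is defined over $K$ together with its $\mathbb{G}_a$-action, and that $h$ is a section of a power of $\cL$ with $h|_X\ne 0$. After the base change made at the beginning of Section~\ref{section:arcs}, Lemma~\ref{lemma:rescaling}(2) gives a nontrivial $\mathbb{G}_a$-action on $X\cap\{h\ne 0\}$. This proves (1).

In (2), the generic fiber is a Fano variety, because ampleness is an open condition. Let $w$ be a $\mathbb{Z}$-valued divisorial valuation on $\cX_{\overline K}$. The set $C(w)$ from Theorem~\ref{theorem:Zhu} is the preimage of a subvariety $Z\subset J_l(\cX_{\overline K})$ of codimension $A(w)$, which we may assume to be defined over $K$. By the maximality of $C(w)$, the subvariety $Z$ is stable under rescaling of the parameter of jets. So it contains the constant jets over its image $F\subsetneq\cX_K$, and $F$ is closed.

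Let $\overline Z$ be the closure of $Z$ in the relative jet scheme $J_l(\cX/R)$. Its image in $\cX$ is the closure of $F$, whose special fiber is non-empty and has dimension less than $n$. Since $\overline Z$ is integral and flat over $R$, its geometric special fiber has pure codimension $A(w)$ in $J_l(X)$. Any component of this fiber gives a thick set $C$. The valuation $w_0=\ord_C$ is divisorial, and $A(w_0)\leqslant A(w)$.

Let $s\in H^0(\cX,\omega_{\cX/R}^{-m})$ satisfy $w(s)\geqslant\lambda$ for an integer $\lambda$, and take $l'\geqslant\max(l,\lambda)$. The preimage of $\overline Z$ in $J_{l'}(\cX/R)$ is integral and flat over $R$. The value of $s$ on the universal jet is divisible by $t^\lambda$ over the generic fiber of this scheme, and hence everywhere on it. Thus $w_0(s|_X)\geqslant\lambda$. Such sections $s$ form a saturated submodule that spans the subspace $\{w\geqslant\lambda\}$ over $\overline K$. It follows that $W_m(w_0)\geqslant W_m(w)$ for all $m$. Since $N_m$ is the same on both fibers for $m\gg 0$, we get $\beta(w)\geqslant\beta(w_0)>0$.
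\end{proof}

Let us say that a smooth polarized variety $(X,L)$ over an algebraically closed field $\Bbbk$ is \emph{good} if $X$ is a K-stable Fano variety or contains no $L$-polar cylinder. Neither of these two conditions changes under an extension of algebraically closed fields. Indeed, cylinders and divisorial valuations persist under such an extension, with the same $\beta$-invariant. Conversely, each of them is defined over a finitely generated extension of $\Bbbk$, which embeds into the algebraic closure of $\Bbbk((t))$. So we can apply Lemma~\ref{lemma:generization} to the constant family over $\Bbbk[[t]]$.

Thus, we can speak of good points of $H_P$. Every specialization in a Noetherian scheme is realized by a discrete valuation ring. Hence, by Lemma~\ref{lemma:generization}, a generization of a good point is good.

\begin{proof}[Proof of Theorem~C]
Put $H=H_P$ and $\mathbf{G}=\mathrm{PGL}_{N+1}$, and let $\overline{\mathbf{G}}\supset\mathbf{G}$ be the projective space of matrices over $\mathbb{Z}$. Consider the immersion
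$$
\mathbf{G}\times H\to\overline{\mathbf{G}}\times H\times H,\qquad(g,h)\mapsto(g,h,gh).
$$
Its image is closed in $\mathbf{G}\times H\times H$. Let $\partial$ be the complement of this image in its closure, and let $\Sigma\subset H\times H$ be the projection of $\partial$. Since $\overline{\mathbf{G}}$ is proper, the set $\Sigma$ is closed.

We claim that the two projections of a point of $\Sigma$ cannot both be good. Take a point of $\partial$ over it. This point is a specialization of a point of $\mathbf{G}\times H$. So there are a discrete valuation ring $R$ and smooth models $\cX,\cY\subset\mathbb{P}^N_R$, whose special fibers correspond to the two projections, such that $\cY_K=g\cX_K$ for some $g\in\mathbf{G}(K)\setminus\mathbf{G}(R)$. The isomorphism given by $g$ does not extend. Indeed, an extension would preserve $\mathcal{O}(1)$, because the special fiber of the regular scheme $\cX$ is an irreducible principal divisor. Since both embeddings are given by complete linear systems, this would imply $g\in\mathbf{G}(R)$. By Theorem~\ref{theorem:cylinder}, both $X$ and $Y$ contain polar cylinders. By Theorem~A, they are not both K-stable Fano varieties. This proves the claim.

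For each irreducible component $\Sigma_i$ of $\Sigma$, choose a projection $\xi_i\in H$ of its generic point that is not good. Let $T_i$ be the closure of the $\mathbf{G}$-orbit of $\xi_i$. It is an irreducible $\mathbf{G}$-invariant closed subset whose generic point is not good. So it contains no good points. Put
$$
H^\circ=H\setminus\bigcup_iT_i.
$$
This is an invariant open subscheme that contains all good points, and $H^\circ\times H^\circ$ is disjoint from $\Sigma$. Therefore, the morphism $\mathbf{G}\times H^\circ\to H^\circ\times H^\circ$ is proper. Being affine, it is finite. Thus, the stack $[H^\circ/\mathbf{G}]$ is separated and has finite diagonal. The last assertion follows from the theorem of Keel and Mori \cite{KM97}.
\end{proof}

\begin{corollary}
The automorphism group scheme of a smooth K-stable Fano variety is finite in every characteristic.
\end{corollary}

\begin{proof}
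Embed the variety by a large multiple of its anticanonical divisor. Its automorphism group scheme is then the stabilizer of a point of $H^\circ$.
\end{proof}

\begin{remark}
\label{remark:limits}
We have not proved that the K-stable locus is itself open in $\mathfrak{M}_P$. We have shown that it is stable under generization and has a separated open neighborhood. Nor do we treat the singular Fano varieties that a proper moduli space would require. Theorem~B fails for singular models by Example~\ref{example:singular}. To extend Theorem~A(1) to them by the method above, one would need an analog of Theorem~\ref{theorem:valuation} in the case when the center of $\ord_Y$ lies in the singular locus of $X$.
\end{remark}

\begin{thebibliography}{DHM01}

\bibitem[Be13]{Be13}
O.~Benoist, \emph{S\'eparation et propri\'et\'e de Deligne--Mumford des champs de modules d'intersections compl\`etes lisses}, J. Lond. Math. Soc. \textbf{87} (2013), 138--156.

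\bibitem[BB73]{BB73}
A.~Bia{\l}ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. \textbf{98} (1973), 480--497.

\bibitem[BX19]{BX19}
H.~Blum, C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019), 609--656.

\bibitem[Ch09]{Ch09}
I.~Cheltsov, \emph{On singular cubic surfaces}, Asian J. Math. \textbf{13} (2009), 191--214.

\bibitem[CPW16]{CPW16}
I.~Cheltsov, J.~Park, J.~Won, \emph{Affine cones over smooth cubic surfaces}, J. Eur. Math. Soc. \textbf{18} (2016), 1537--1564.

\bibitem[Co96]{Co96}
A.~Corti, \emph{Del Pezzo surfaces over Dedekind schemes}, Ann. of Math. \textbf{144} (1996), 641--683.

\bibitem[DL99]{DL99}
J.~Denef, F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem[DHM01]{DHM01}
H.~Derksen, O.~Hadas, L.~Makar-Limanov, \emph{Newton polytopes of invariants of additive group actions}, J. Pure Appl. Algebra \textbf{156} (2001), 187--197.

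\bibitem[ELM04]{ELM04}
L.~Ein, R.~Lazarsfeld, M.~Musta\c{t}\u{a}, \emph{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004), 1229--1244.

\bibitem[EMY03]{EMY03}
L.~Ein, M.~Musta\c{t}\u{a}, T.~Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

\bibitem[Fu19]{Fu19}
K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019), 309--338.

\bibitem[Gr61]{Gr61}
M.~Greenberg, \emph{Schemata over local rings}, Ann. of Math. \textbf{73} (1961), 624--648.

\bibitem[KM97]{KM97}
S.~Keel, S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997), 193--213.

\bibitem[KPZ11]{KPZ11}
T.~Kishimoto, Yu.~Prokhorov, M.~Zaidenberg, \emph{Group actions on affine cones}, Affine algebraic geometry, CRM Proc. Lecture Notes \textbf{54} (2011), 123--163.

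\bibitem[Li17]{Li17}
C.~Li, \emph{K-semistability is equivariant volume minimization}, Duke Math. J. \textbf{166} (2017), 3147--3218.

\bibitem[LWX19]{LWX19}
C.~Li, X.~Wang, C.~Xu, \emph{On the proper moduli spaces of smoothable K\"ahler--Einstein Fano varieties}, Duke Math. J. \textbf{168} (2019), 1387--1459.

\bibitem[MM64]{MM64}
T.~Matsusaka, D.~Mumford, \emph{Two fundamental theorems on deformations of polarized varieties}, Amer. J. Math. \textbf{86} (1964), 668--684.

\bibitem[Mi78]{Mi78}
M.~Miyanishi, \emph{Lectures on curves on rational and unirational surfaces}, Tata Institute of Fundamental Research, Bombay, 1978.

\bibitem[Pa01]{Pa01}
J.~Park, \emph{Birational maps of del Pezzo fibrations}, J. Reine Angew. Math. \textbf{538} (2001), 213--221.

\bibitem[Se04]{Se04}
J.~Sebag, \emph{Int\'egration motivique sur les sch\'emas formels}, Bull. Soc. Math. France \textbf{132} (2004), 1--54.

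\bibitem[Se79]{Se79}
J.-P.~Serre, \emph{Local fields}, Graduate Texts in Mathematics \textbf{67}, Springer, 1979.

\bibitem[SSY16]{SSY16}
C.~Spotti, S.~Sun, C.~Yao, \emph{Existence and deformations of K\"ahler--Einstein metrics on smoothable $\mathbb{Q}$-Fano varieties}, Duke Math. J. \textbf{165} (2016), 3043--3083.

\bibitem[Zh17]{Zh17}
Z.~Zhu, \emph{Log canonical thresholds in positive characteristic}, Math. Z. \textbf{287} (2017), 1235--1253.

\end{thebibliography}

\end{document}
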